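\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cI}{\mathcal I}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}

\begin{document}

\title{\bf From Many-Body To Two-Body And Back:\\
Classification Of Local Hamiltonian Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the ground energy of Hamiltonians that are assembled, with weights of
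either sign, from a fixed finite set $\cS$ of interactions. For qubits, Cubitt and
Montanaro classified this problem when the interactions involve at most two qubits,
and when all one-qubit terms are supplied for free. We remove both assumptions.
For every finite set $\cS$ of qubit interactions with algebraic entries, of any
arity, the problem of estimating
\[
\lambda_{\min}\Big(\sum_i w_iH_i\Big),\qquad H_i\in\cS,
\]
to inverse polynomial precision is in P, NP-complete, StoqMA-complete or
QMA-complete, according to an explicit linear algebraic criterion. For sites of any
dimension, we prove that the problem is in P if every interaction is a sum of
one-site terms, and is NP-hard otherwise. Both results go through a pinning
theorem, which shows that constants can be added to $\cS$, in a basis selected by
$\cS$ itself, without changing the complexity.
\end{abstract}

\section{Introduction}

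Constraint problems have been classified in several frameworks. For Boolean
satisfiability there is the dichotomy of Schaefer~\cite{Schaefer}. For optimization
there is the dichotomy for finite-valued CSP~\cite{TZ}, and its predecessors for
weights of arbitrary sign~\cite{Jonsson,JK}. For exact counting, the complex Boolean
Holant problems~\cite{LMW} and the amplitudes of qubit circuits~\cite{LM} have
recently been classified. The quantum counterpart of constraint optimization is the
local Hamiltonian problem, which is complete for QMA~\cite{KSV,KKR}. This paper
concerns its classification by the type of the constraints.

We describe the framework briefly. A \emph{site} is a copy of $\mathbb C^d$, and an
\emph{interaction} is a Hermitian operator on a constant number of sites. Fix a
finite set $\cS$ of interactions. An instance of $\cS$-\textsc{Hamiltonian} is a sum
$\sum_i w_iH_i$, in which each $H_i$ is a member of $\cS$ applied to some tuple of
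sites, and the $w_i$ are polynomially bounded weights of either sign. The task is to
estimate the least eigenvalue to inverse polynomial precision. For example, write
$X,Y,Z$ for the Pauli matrices. Then $\cS=\{Z\otimes Z\}$ gives \textsc{Max-Cut} with
signed weights, and $\cS=\{Z\otimes Z,X\}$ gives the transverse field Ising model.

Cubitt and Montanaro~\cite{CM} proved two classification theorems for $d=2$. The
first covers interactions on at most two qubits. The second covers any arity, but
assumes that all one-qubit terms are freely available. Together with a theorem of
Bravyi and Hastings~\cite{BH}, they show that each of these problems is in P or is
complete for NP, StoqMA or QMA. The case of higher arity without free terms was left
open in~\cite{CM}. Later work on two-qubit interactions dealt with restricted signs
and lattices~\cite{PM17}, with simulation~\cite{CMP}, and with product
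states~\cite{KPTWY}. For $d>2$, Piddock and Montanaro~\cite{PM21} gave a
classification with free one-site terms, and treated several specific two-site
families without them. To our knowledge, no classification for arbitrary
interactions without free terms was known in any dimension.

The difficulty is symmetry. A one-site term pins an auxiliary site to a fixed state,
and pinning is the usual way to lower the arity. But every Hamiltonian built from
$\{X^{\otimes4},Z^{\otimes4}\}$ commutes with $X^{\otimes n}$ and with
$Z^{\otimes n}$. Hence no qubit is pinned in a non-degenerate ground state, and there
is no evident way to begin.

In outline, our proof parallels the strategy by which Cai, Huang and Lu~\cite{CHL} classified symmetric
Holant$^c$ problems. They pin a constraint down to small arity, and change the basis
on every edge so that this constraint becomes \textsc{Equality}. They then import the
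dichotomy for \#CSP, the framework in which \textsc{Equality} is free. The point is
that the missing constraints need not be produced in a prescribed basis. It is enough
to produce them in a basis dictated by the given constraints. In our setting even the
constants are missing, so the steps come in a different order. A large block of sites
plays the role of \textsc{Equality}: it hands one classical value to any number of
terms. From such blocks we obtain constants, in a basis that we do not control. The
constants lower the arity to two, where the classification of~\cite{CM} applies.

Our first result (Section~\ref{sec:pin}) is the pinning theorem, which holds in every
dimension. Left to themselves, the blocks may settle into many different
configurations, and these need not be related by a symmetry of $\cS$. We show that
finitely many penalty terms confine the blocks to a set of configurations on which
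\emph{every} instance has the same ground energy. The proof rests on Hilbert's basis
theorem and on the fact that a ground energy is a root of a determinant.

Our second result (Section~\ref{sec:dich}) is a dichotomy for all dimensions and all
arities. If every member of $\cS$ is a sum of one-site terms, then
$\cS$-\textsc{Hamiltonian} is in P. Otherwise it is NP-hard. Here we apply the pinning
theorem repeatedly, until the continuum of states of a site has been cut down to a
finite metric space on which \textsc{Max-Cut} can be expressed.

Our third and main result (Sections~\ref{sec:two} and~\ref{sec:main}) is the complete
classification for qubits, which answers the question of~\cite{CM}. Let the
\emph{rank} of $\cS$ be the dimension of the space of Pauli directions that occur in
terms of weight at least two. Rank zero gives a problem in P. Rank one gives an
NP-complete problem if $\cS$ is diagonal in a common one-qubit basis, and a
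StoqMA-complete problem if it is not. Rank two or three always gives a QMA-complete
problem. As in~\cite{CHL}, the boundary is described up to one change of basis,
applied to all sites at once.

Several ingredients come from elsewhere. That large blocks behave classically goes
back to Lieb~\cite{Lieb}. The use of informationally complete measurements to prove
such statements appears in Brand\~ao and Harrow~\cite{BrH}, and
Piddock~\cite{Piddock} reduces a product state problem to a quantum one in his work on
Quantum Max-Cut. Our blocks are quantum reference frames in the sense of~\cite{BRS}.
The pinning theorem is modeled on the addition of constants to a core in classical
CSP~\cite{BJK,TZ}. The gadgets of Section~\ref{sec:two} use standard second order
perturbation theory~\cite{KKR,OT,BH}. Our reductions need interaction graphs of
unbounded degree and weights of both signs. We make no claim about lattices or
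restricted signs, and for $d>2$ we do not separate the NP-hard cases further.

\section{Preliminaries}\label{sec:prelim}

Fix $d\ge2$. An \emph{interaction} of arity $k$ is a Hermitian operator on
$(\mathbb C^d)^{\otimes k}$ with algebraic entries. Its tensor factors are its
\emph{legs}. It is \emph{scalar} if it is a multiple of the identity. It is
\emph{1-local} if it is a sum of operators that each act on at most one leg. A
\emph{language} is a finite set of interactions. We write $\lambda(H)$ for the least
eigenvalue of $H$, and $\|H\|$ for the operator norm. The letter $C$ and the constants
in $O(\cdot)$ may depend on the language and on other fixed objects, but never on the
input.

An \emph{instance} $\Gamma$ over a language $\cS$ is a set of sites together with a
list of terms. A term consists of a rational weight $w_i$, a member of $\cS$, and an
assignment of its legs to distinct sites. The weighted sum of the terms is $H_\Gamma$.
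We put $|\Gamma|=1+\sum_i|w_i|$. The \emph{size} of $\Gamma$ is the sum of $|\Gamma|$,
the number of sites, and the bit length of $\Gamma$.

\begin{definition}
The promise problem $\cS$-\textsc{Hamiltonian} is the following.

Input: An instance $\Gamma$ over $\cS$ and rationals $a<b$, such that
$\lambda(H_\Gamma)\le a$ or $\lambda(H_\Gamma)\ge b$.

Output: Whether $\lambda(H_\Gamma)\le a$.
\end{definition}

The size of the input includes $1/(b-a)$. After idle sites are added, this agrees with
the usual convention that the weights and $1/(b-a)$ are polynomial in the number of
sites.

An \emph{energy problem} assigns a real value to each of its instances. We identify a
language $\cS$ with the energy problem $\Gamma\mapsto\lambda(H_\Gamma)$.

\begin{definition}
For energy problems $A$ and $B$, we write $A\le B$ if there is an algorithm of the
following kind. Given an instance $\Gamma$ of $A$ and a rational
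$\varepsilon\in(0,1)$, it outputs an instance $\Gamma'$ of $B$ and a rational $c$ with
$|A(\Gamma)-B(\Gamma')-c|\le\varepsilon$. The running time and the size of $\Gamma'$
are polynomial in the size of $\Gamma$, in $1/\varepsilon$, and in the bit length of
$\varepsilon$.
\end{definition}

This relation is transitive. Taking $\varepsilon$ to be at most $(b-a)/3$ turns it into
a polynomial time many-one reduction between the promise problems. We call $\cL$ an
\emph{extension} of $\cS$ if $\cL\supseteq\cS$ and $\cL\le\cS$.

Two simple facts will be used without comment. First, we get an extension by adding
any linear combination, with real algebraic coefficients, of the identity and of
placements of members of $\cS$. Indeed, real weights can be rounded to rationals with
exponentially small error. Second, if $U$ is a one-site unitary with algebraic
entries, then conjugating every leg of every interaction by $U$ changes no energy.
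This is the holographic transformation of our setting.

Let $\cD$ be the set of density matrices on $\mathbb C^d$. It is compact and
semialgebraic, and its real linear span is the space of all Hermitian matrices. To
\emph{contract} leg $j$ of $H$ with a Hermitian matrix $\rho$ is to form
$\tr_j(\rho_jH)$, an operator on the remaining legs.

\begin{definition}
A \emph{hybrid instance} $\Gamma$ over $\cS$ has sites and also \emph{variables}
$\rho=(\rho_1,\dots,\rho_t)$. In each term, the legs are assigned to distinct sites or
variables, and a leg assigned to a variable is contracted with it. This gives an
operator $H_\Gamma(\rho)$ on the sites. Its \emph{energy} is
$E_\Gamma(\rho)=\lambda(H_\Gamma(\rho))$.
\end{definition}

Each term is linear in each of the variables that it contains. So, for $\rho$ and
$\rho'$ with entries in a fixed bounded set,
\begin{equation}\label{eq:lip}
|E_\Gamma(\rho)-E_\Gamma(\rho')|\le\|H_\Gamma(\rho)-H_\Gamma(\rho')\|
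\le C\sum_i|w_i|\sum_{j\text{ in term }i}\|\rho_j-\rho'_j\|.
\end{equation}
If two hybrid instances share variables but no sites, the energy of their union is the
sum of their energies.

\section{Pinning Theorem for Arbitrary Interactions}\label{sec:pin}

In this section we show how to add constants to an arbitrary language $\cS$. We first
realize variables that range over all of $\cD$. Then we restrict their range, and
finally we freeze them.

\begin{lemma}\label{lem:block}
The energy problem that maps a hybrid instance $\Gamma$ over $\cS$ to
$\min_{\rho\in\cD^t}E_\Gamma(\rho)$ reduces to $\cS$. Here the number $t$ of variables
is part of the input.
\end{lemma}

\begin{proof}
Replace each variable by a block of $N$ new sites. Replace each term by its average
over all ways to choose, for each contracted leg, one site from the corresponding
block. The variables in a term are distinct, so the result is an ordinary instance
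over $\cS$, with $N^{O(1)}$ terms for each original term. Call its Hamiltonian
$\widehat H$, and let $E^*=\min_\rho E_\Gamma(\rho)$. We claim that
\begin{equation}\label{eq:block}
E^*-C|\Gamma|N^{-1/4}\le\lambda(\widehat H)\le E^*.
\end{equation}
The lemma then follows with $N=\lceil (C|\Gamma|/\varepsilon)^4\rceil$. For the upper
bound, put block $j$ in the state $\rho_j^{\otimes N}$, where $\rho$ is a minimizer.

For the lower bound, fix $d^2$ linearly independent positive semidefinite matrices
$F_a$ with $\sum_aF_a=I$. Let $D_a$ be the dual basis of the Hermitian matrices, so
that $\tr(D_aF_b)=\delta_{ab}$. Then $\tr D_a=1$, and
\begin{equation}\label{eq:dual}
A=\sum_a\tr(AD_a)F_a\qquad\text{for every one-site operator }A.
\end{equation}
Take any state $\omega$ of all the sites, and apply the measurement $\{F_a\}$ to each
site $q$ of each block. Let $a_q$ be the outcome, and let $\omega'$ be the state of the
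original sites conditioned on all outcomes. Let $\hat\rho_j$ be the average of
$D_{a_q}$ over the sites $q$ of block $j$. It is Hermitian, has trace one, and lies in
a fixed bounded set. Applying \eqref{eq:dual} to each leg that lies in a block gives
\begin{equation}\label{eq:avg}
\tr(\omega\widehat H)=\mathbb E\,\tr\big(\omega'H_\Gamma(\hat\rho)\big)
\ge\mathbb E\,E_\Gamma(\hat\rho).
\end{equation}

It remains to show that $\hat\rho_j$ is close to $\cD$. Fix a unit vector $\psi$, and
put $x_a=\bra\psi D_a\ket\psi$ and $s=N^{-1/2}$. By \eqref{eq:dual} we have
$\sum_ax_aF_a=\ket\psi\bra\psi$. Hence
\[
0\preceq M:=\sum_ae^{-sx_a}F_a\preceq I-s\ket\psi\bra\psi+Cs^2I\preceq(1+C/N)I .
\]
With $M^{\otimes N}$ acting on block $j$, it follows that
\[
\mathbb E\exp\big(-\sqrt N\,\bra\psi\hat\rho_j\ket\psi\big)
=\tr(\omega M^{\otimes N})\le e^C .
\]
Put $\delta=N^{-1/4}$. By Markov's inequality, $\bra\psi\hat\rho_j\ket\psi<-\delta$
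has probability at most $\exp(C-N^{1/4})$. Take a union bound over a $\delta$-net of
unit vectors, of size $O(\delta^{-2d})$. It shows that
$\hat\rho_j\succeq-O(\delta)I$, except with probability $O(\delta)$. A Hermitian
matrix of trace one with this lower bound is within $O(\delta)$ of $\cD$, as one sees
by mixing it with $I/d$. Thus $\mathbb E\dist(\hat\rho_j,\cD)=O(\delta)$ for each $j$.
Now replace each $\hat\rho_j$ in \eqref{eq:avg} by a nearest point of $\cD$, and use
\eqref{eq:lip}. This gives the lower bound in \eqref{eq:block}.
\end{proof}

A \emph{test} on $r$ variables is a fixed hybrid instance with $r$ variables. For a
non-empty compact set $K\subseteq\cD^r$ and a test $\Theta$, let $K^\Theta$ be the set
of points of $K$ at which $E_\Theta$ attains its minimum over $K$.

\begin{definition}
A set $K\subseteq\cD^r$ is \emph{definable} over $\cS$ if it is obtained from $\cD^r$
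by finitely many steps $K\mapsto K^\Theta$, where each $\Theta$ is a test over $\cS$.
\end{definition}

A definable set is non-empty and compact. By Theorem~\ref{thm:rag}, it is
semialgebraic over the real algebraic numbers. It remains definable over any larger
language. A Cartesian product of definable sets is definable: apply the tests of each
factor to the variables of that factor.

For $K\subseteq\cD^r$, let $\cS|K$ be the following energy problem. An instance is a
hybrid instance $\Gamma$ over $\cS$ whose variables are partitioned into ordered
$r$-tuples. Its value is the minimum of $E_\Gamma$ over all assignments that put every
tuple in $K$.

\begin{lemma}\label{lem:def}
If $K$ is definable over $\cS$, then $\cS|K\le\cS$.
\end{lemma}

\begin{proof}
The case $K=\cD^r$ is Lemma~\ref{lem:block}. By induction, it suffices to prove
$\cS|K'\le\cS|K$ when $K$ is definable and $K'=K^\Theta$. Let $e$ be the minimum of
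$E_\Theta$ on $K$. It is an algebraic number. By the {\L}ojasiewicz inequality
(Theorem~\ref{thm:rag}), there are constants $c>0$ and $q\ge1$ such that
\[
E_\Theta(\tau)-e\ge c\,\dist(\tau,K')^q\qquad(\tau\in K).
\]
Let $\Gamma$ be an instance of $\cS|K'$ with $m$ tuples and value $v$. Attach to each
tuple a copy of $\Theta$, on new sites, with all weights multiplied by a positive
integer $\Lambda$. Let $v'$ be the value of the result as an instance of $\cS|K$.
Clearly $v'\le v+m\Lambda e$.

Conversely, assign points of $K$ to the tuples, and let $\delta$ be the largest
distance from one of them to $K'$. Move each to a nearest point of $K'$. By
\eqref{eq:lip}, the energy of the original assignment in the new instance is at least
\[
v+m\Lambda e-C|\Gamma|\delta+c\Lambda\delta^q .
\]
Choose $\Lambda\ge(C|\Gamma|)^q/(c\,\varepsilon^{q-1})$. Then either
$C|\Gamma|\delta\le\varepsilon$, or $c\Lambda\delta^q\ge C|\Gamma|\delta$. In both
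cases the energy is at least $v+m\Lambda e-\varepsilon$. Finally, $\Lambda$ is
polynomially bounded, and $m\Lambda e$ can be computed to the required precision.
\end{proof}

Let $\cI(K)$ be the ideal of real polynomials, in the real coordinates of $r$ Hermitian
matrices, that vanish on $K$. The next lemma is the reason that the process of
restriction must stop.

\begin{lemma}\label{lem:ideal}
If $K^\Theta\ne K$, then $\cI(K^\Theta)$ strictly contains $\cI(K)$.
\end{lemma}

\begin{proof}
Let $e$ be the minimum of $E_\Theta$ on $K$, and let
$p(\tau)=\det(H_\Theta(\tau)-eI)$. This is a real polynomial, and it vanishes on
$K^\Theta$. If $\tau\in K\setminus K^\Theta$, then every eigenvalue of $H_\Theta(\tau)$
exceeds $e$, so $p(\tau)\ne0$.
\end{proof}

For a point $\tau\in\cD^r$ with algebraic entries, let $\cS[\tau]$ consist of $\cS$ and
all interactions obtained from a member of $\cS$ by contracting some legs with distinct
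coordinates of $\tau$. It is again a language.

\begin{theorem}[Pinning Theorem]\label{thm:pin}
Every set $K\subseteq\cD^r$ that is definable over $\cS$ contains a point $\tau$ with
algebraic entries such that $\cS[\tau]$ is an extension of $\cS$.
\end{theorem}

\begin{proof}
By Hilbert's basis theorem, among the subsets of $K$ that are definable over $\cS$
there is one, $K_*$, whose ideal is maximal under inclusion. Let $\Gamma$ be any hybrid
instance over $\cS$ with $r$ variables. Then $K_*^\Gamma$ is also a definable subset of
$K$, so $K_*^\Gamma=K_*$ by Lemma~\ref{lem:ideal}. In other words, $E_\Gamma$ is
constant on $K_*$, for every $\Gamma$.

Choose $\tau\in K_*$ with algebraic entries. An instance over $\cS[\tau]$ is a hybrid
instance $\Gamma$ over $\cS$ with $r$ variables, evaluated at $\tau$. Its ground energy
is $E_\Gamma(\tau)=\min_{K_*}E_\Gamma$. Therefore $\cS[\tau]\le\cS|K_*\le\cS$, by
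Lemma~\ref{lem:def}.
\end{proof}

We cannot choose which point of $K$ is pinned. We can, however, choose $K$ so that all
of its points are useful. For a one-site Hermitian operator $A$, let $\nu(A)$ be its
largest eigenvalue minus its least. Placing $A$ on one site and $-A$ on another gives
ground energy $-\nu(A)$.

\begin{corollary}\label{cor:pin}
Let $\cS$ be a language.
\begin{enumerate}
\item If some member of $\cS$ is not scalar, then some extension of $\cS$ contains a
one-site interaction that is not scalar.
\item If some member of $\cS$ is not 1-local, then some extension of $\cS$ contains a
two-site interaction that is not 1-local.
\end{enumerate}
\end{corollary}

\begin{proof}
Expand the given interaction $H$, of arity $k$, in tensor products of the identity and
a basis of the traceless Hermitian matrices. In the first case we may assume $k\ge2$.
Some product that occurs is traceless on some leg. Contract all other legs with
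variables, and call the result $A(\rho)$. Since $\cD$ spans the Hermitian matrices,
$A(\rho)$ is not scalar for some $\rho\in\cD^{k-1}$. So the test with energy
$-\nu(A(\rho))$ defines a set on which $A(\rho)$ is never scalar. Apply
Theorem~\ref{thm:pin} to this set.

In the second case we may assume $k\ge3$. Some product that occurs is traceless on two
legs. Contract all other legs with variables, and call the result $T(\rho)$. As before,
it fails to be 1-local for some $\rho$. On four sites $a,a',b,b'$, use the test
\[
T(\rho)_{ab}-T(\rho)_{a'b}-T(\rho)_{ab'}+T(\rho)_{a'b'} .
\]
The 1-local part of $T(\rho)$ cancels. The four copies of the remaining part are
traceless, and are mutually orthogonal in the trace inner product. Hence the energy of
the test is negative exactly when $T(\rho)$ is not 1-local. Apply Theorem~\ref{thm:pin}
again.
\end{proof}

\section{Dichotomy Theorem for Every Local Dimension}\label{sec:dich}

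In this section we reduce \textsc{Max-Cut} to any language $\cS$ that has a member
which is not 1-local. By Corollary~\ref{cor:pin}, we may assume that $\cS$ contains a
two-site interaction $T$ that is not 1-local.

The function $\nu$ is a norm on the traceless Hermitian matrices. For
$z=(\rho,\rho')\in\cD^2$, contract the first leg of $T$ with $\rho-\rho'$, and let
$f(z)$ be the traceless part of the result. Exchanging $\rho$ and $\rho'$ negates
$f(z)$. As $T$ is not 1-local, $f$ is not identically zero. We rescale $T$ by an
algebraic number so that the maximum of $\nu(f(z))$ on $\cD^2$ is $1$.

For pairs of variables $z$ and $z'$, the functions $-\nu(f(z))$ and
$-\nu(f(z)\pm f(z'))$ are energies of hybrid instances with two sites. So any sum of
such functions is the energy of a hybrid instance. If $z'$ is instead a fixed pair of
coordinates of a point $\tau$, the same holds over $\cS[\tau]$. These are the only
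tests that we use explicitly in this section. Our first goal is a finite range for $f$.

\begin{lemma}\label{lem:finite}
There are an extension $\cL$ of $\cS$ and a set $K\subseteq\cD^2$, definable over
$\cL$, such that $\mathcal Y=f(K)$ is finite, has at least two points, and satisfies
\begin{equation}\label{eq:flat}
\nu(x+y)+\nu(x-y)=2\qquad\text{for all }x,y\in\mathcal Y.
\end{equation}
\end{lemma}

\begin{proof}
Call $(\cL,K)$ \emph{admissible} if $\cL$ is an extension of $\cS$, the set
$K\subseteq\cD^2$ is definable over $\cL$ and invariant under exchange of the two
coordinates, and $\nu(f(z))=1$ on $K$. The test $-\nu(f(z))$ gives an admissible pair.
Choose an admissible pair with $\cI(K)$ maximal. The set $\mathcal Y=f(K)$ consists of
unit vectors and is closed under negation, so it has at least two points.

By the triangle inequality, the left side of \eqref{eq:flat} is at least $\nu(2x)=2$.
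Suppose that it is sometimes larger. The pairs $(z,z')\in K\times K$ that maximize
$\nu(f(z)+f(z'))+\nu(f(z)-f(z'))$ form a definable set. By Theorem~\ref{thm:pin}, this
set has a point $\tau=(z_0,z_1)$ such that $\cL[\tau]$ is an extension of $\cL$. Put
$x_0=f(z_0)$. Over $\cL[\tau]$ there is a test $\Theta$ with
\[
E_\Theta(z)=-\nu(f(z)+x_0)-\nu(f(z)-x_0).
\]
This function is invariant under exchange of the coordinates of $z$. It equals $-2$ at
$z_0$, and it is less than $-2$ at $z_1$. So $(\cL[\tau],K^\Theta)$ is admissible, and
$K^\Theta\ne K$. By Lemma~\ref{lem:ideal}, this contradicts the maximality of $\cI(K)$.
Thus \eqref{eq:flat} holds.

For each $x\in\mathcal Y$, choose a real linear functional $\varphi_x$ of dual norm $1$
with $\varphi_x(x)=1$. For $y\in\mathcal Y$ we have $1\pm\varphi_x(y)\le\nu(x\pm y)$.
By \eqref{eq:flat}, both inequalities are equalities. So $\nu(x-y)=1-\varphi_x(y)$, and
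likewise $\nu(x-y)=1-\varphi_y(x)$. Adding these gives
\[
(\varphi_x-\varphi_y)(x-y)=2\nu(x-y).
\]
Hence $\varphi_x$ and $\varphi_y$ are at distance at least $2$ in the dual norm whenever
$x\ne y$. The dual unit ball is compact, so $\mathcal Y$ is finite.
\end{proof}

\begin{lemma}\label{lem:cut}
There are an extension $\cL'$ of $\cS$, a set $K'\subseteq\cD^2$ definable over $\cL'$,
and an algebraic number $D>0$ with the following property. For every graph $G$ on
$\{1,\dots,n\}$,
\begin{equation}\label{eq:cut}
\max_{z_1,\dots,z_n\in K'}\ \sum_{ij\in E(G)}\nu\big(f(z_i)-f(z_j)\big)
=D\cdot\operatorname{maxcut}(G).
\end{equation}
\end{lemma}

\begin{proof}
Take $\cL$ and $K$ from Lemma~\ref{lem:finite}. Consider all pairs $(\cL',K')$ such
that $\cL'$ is an extension of $\cL$, the set $K'\subseteq K$ is definable over $\cL'$,
and $|f(K')|\ge2$. Choose one with $|f(K')|$ least. Let $D$ be the diameter of $f(K')$
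in the norm $\nu$. It is algebraic by Theorem~\ref{thm:rag}. Assigning two points at
distance $D$ to the two sides of a maximum cut shows that the left side of
\eqref{eq:cut} is at least the right side.

Suppose that it is strictly larger for some $G$. Then the values $f(z_i)$ include at
least three distinct points, in every optimal assignment. The optimal assignments form
a definable subset of $(K')^n$. By Theorem~\ref{thm:pin}, there is an optimal
assignment $\tau$ such that $\cL'[\tau]$ is an extension of $\cL'$. Take three distinct
values $x,x',x''$ of $f$ on $\tau$, named so that $x,x'$ is a closest pair among them.
Over $\cL'[\tau]$, consider the test $\Theta$ with energy
\[
-\nu(f(z)+x)-\nu(f(z)+x')=\nu(f(z)-x)+\nu(f(z)-x')-4\qquad(z\in K'),
\]
where the equality is \eqref{eq:flat}. By the triangle inequality, its minimum on $K'$
is $\nu(x-x')-4$, and this is attained when $f(z)$ is $x$ or $x'$. When $f(z)=x''$, the
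energy is at least $2\nu(x-x')-4$, which is larger. So $f((K')^\Theta)$ contains $x$
and $x'$ but not $x''$. This contradicts the choice of $K'$.
\end{proof}

\begin{theorem}\label{thm:dich}
Let $\cS$ be a language on sites of any dimension $d$. Then $\cS$-\textsc{Hamiltonian}
is NP-hard unless every member of $\cS$ is 1-local, in which case it is in P.
\end{theorem}

\begin{proof}
If every member is 1-local, then $H_\Gamma$ is a sum of $d\times d$ matrices acting on
different sites. We approximate their least eigenvalues and add them.

Otherwise, the negative of the left side of \eqref{eq:cut} is the value of an instance
of $\cL'|K'$ of polynomial size. By Lemma~\ref{lem:def}, $\cL'|K'\le\cL'\le\cS$. An
estimate of this value to within $D/3$ determines $\operatorname{maxcut}(G)$, and
\textsc{Max-Cut} is NP-complete~\cite{GJS}.
\end{proof}

\section{Reductions Between Many-Body and Two-Body Interactions}\label{sec:two}

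From now on $d=2$. Write $(\sigma_1,\sigma_2,\sigma_3)=(X,Y,Z)$, and
$v\cdot\sigma=\sum_\mu v_\mu\sigma_\mu$ for $v\in\mathbb R^3$. Given an interaction $H$
and a leg $j$, we can write uniquely
\begin{equation}\label{eq:leg}
H=I\otimes G_0+\sum_{\mu=1}^3\sigma_\mu\otimes G_\mu ,
\end{equation}
where the first factor is leg $j$. Put $H^j(v)=\sum_{\mu=1}^3v_\mu G_\mu$.

\begin{definition}
Let $\cN(\cS)$ be the space of all $v\in\mathbb R^3$ such that $H^j(v)$ is scalar for
every $H\in\cS$ and every leg $j$. The \emph{coupling space} of $\cS$ is
$\cC(\cS)=\cN(\cS)^\perp$. The \emph{rank} of $\cS$ is $\dim\cC(\cS)$.
\end{definition}

A change of basis rotates $\cC(\cS)$. The $\mu$-th coordinate vector lies in
$\cN(\cS)$ exactly when $\sigma_\mu$ occurs in no Pauli string of weight at least two
in the expansion of a member of $\cS$. So the rank is zero exactly when all members are
1-local. The rank is at most one exactly when, after a change of basis, each member is
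a diagonal matrix plus a 1-local one.

A \emph{restriction} of $H$ is an interaction obtained by contracting some legs of $H$,
each with $\ket0\bra0$ or $\ket1\bra1$. We count $H$ as a restriction of itself.

\begin{theorem}\label{thm:two}
Let $\cS$ be a qubit language that contains $Z$. Then there is a language $\cS_2$, of
interactions of arity at most two, such that $\cS_2\le\cS$ and
$\cC(\cS_2)\supseteq\cC(\cS)$. Moreover, $\cS_2$ contains every one-qubit restriction
of every member of $\cS$.
\end{theorem}

Restrictions alone are not enough. For example, every restriction of $X^{\otimes4}$ to
two legs is zero. The following two lemmas deal with the diagonal and the off-diagonal
entries of the operators $G_\mu$ respectively. Both use Proposition~\ref{prop:pert} in
the Appendix. For $x\in\{0,1\}^m$, the \emph{penalty for $x$} on $m$ qubits is
$\sum_i(I-(-1)^{x_i}Z_i)/2$. Its eigenvalue on $\ket y$ is the Hamming distance
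$h(x,y)$.

\begin{lemma}\label{lem:restrict}
If $Z\in\cS$ and $H'$ is a restriction of some $H\in\cS$, then $\cS\cup\{H'\}\le\cS$.
\end{lemma}

\begin{proof}
Replace each occurrence of $H'$ by $H$, with new qubits on the contracted legs. Let $W$
be the resulting Hamiltonian. Let $H_0$ be the sum of the penalties for the values to
which these legs were restricted. Then $W$, compressed to the kernel of $H_0$, is the
given Hamiltonian. Apply Proposition~\ref{prop:pert} with $V=0$ and a polynomially
large $\Delta$.
\end{proof}

\begin{lemma}\label{lem:mediator}
Let $Z\in\cS$, let $H\in\cS$ have arity $k\ge2$, and let $j$ be a leg of $H$. There is
an interaction $T=\sum_{\mu,\mu'}\chi_{\mu\mu'}\,\sigma_\mu\otimes\sigma_{\mu'}$, with
$\chi$ real and symmetric, such that $\cS\cup\{T\}\le\cS$ and
\[
\chi v=0\quad\Longrightarrow\quad H^j(v)\text{ is diagonal.}
\]
\end{lemma}

\begin{proof}
Use the notation of \eqref{eq:leg}. The operator $G_0$ is the average of the two
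restrictions of leg $j$. By Lemma~\ref{lem:restrict}, we may therefore add
$\widetilde H=\sum_{\mu=1}^3\sigma_\mu\otimes G_\mu$ to the language. For
$x,y\in\{0,1\}^{k-1}$, put
\[
B_{yx}=\sum_{\mu=1}^3\bra yG_\mu\ket x\,\sigma_\mu .
\]
These are traceless $2\times2$ matrices, and $B_{xy}=B_{yx}^\dagger$. Each $B_{xx}$ is a
restriction of $\widetilde H$, so we may add these as well. Define
\[
T=2\sum_{x\ne y}\frac{B_{xy}\otimes B_{yx}}{h(x,y)},
\qquad\text{so that}\qquad
\chi_{\mu\mu'}=2\sum_{x\ne y}
\frac{\bra xG_\mu\ket y\bra yG_{\mu'}\ket x}{h(x,y)} .
\]
Both sums are over ordered pairs. Exchanging $x$ and $y$ shows that $\chi$ is real and
symmetric. Also
\[
v^{\mathsf T}\chi v=2\sum_{x\ne y}\frac{|\bra xH^j(v)\ket y|^2}{h(x,y)} ,
\]
which proves the stated implication.

Now take an instance over $\cS\cup\{T\}$. Let $W$ be the sum of its terms from $\cS$.
For each other term $wT_{pq}$, with $w\ne0$, put $s=-\operatorname{sign}(w)$. For this
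term and each $x\in\{0,1\}^{k-1}$, introduce a new register $A_x$ of $k-1$ qubits. Add
the penalty for $x$ on $A_x$ to $H_0$, and add to $V$ the operator
\[
\sqrt{|w|}\,\Big[\big(\widetilde H_{p,A_x}-(B_{xx})_p\big)
+s\big(\widetilde H_{q,A_x}-(B_{xx})_q\big)\Big].
\]
Let $P$ be the projector onto the kernel of $H_0$. The subtracted terms make $PVP=0$.
A summand of $V$ changes only its own register, so different registers give no cross
terms in $PVH_0^{-1}VP$. Hence the term $wT_{pq}$ contributes
\[
-|w|\sum_{x\ne y}\frac{1}{h(x,y)}
\big((B_{xy})_p+s(B_{xy})_q\big)\big((B_{yx})_p+s(B_{yx})_q\big)
\]
to $-PVH_0^{-1}VP$. The products that involve both $p$ and $q$ add up to
$-s|w|T_{pq}=wT_{pq}$. In the products that involve only $p$, pair $(x,y)$ with
$(y,x)$. This gives the anticommutator $B_{xy}B_{yx}+B_{yx}B_{xy}$, which is scalar,
because both factors are traceless $2\times2$ matrices. The same holds for $q$.

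So $PWP-PVH_0^{-1}VP$ is the given Hamiltonian plus a computable scalar. The norms of
$V$ and $W$ are polynomially bounded. Proposition~\ref{prop:pert}, with a polynomially
large $\Delta$, completes the reduction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
Let $\cS_2$ consist of all restrictions of members of $\cS$ that have one or two legs,
together with the interactions $T$ of Lemma~\ref{lem:mediator}, for all $H$ and $j$.
Adding these finitely many interactions one at a time shows that $\cS_2\le\cS$.

It remains to prove that $\cN(\cS_2)\subseteq\cN(\cS)$. Let $v\in\cN(\cS_2)$. Let
$H\in\cS$ have arity at least two, and let $j$ be a leg of $H$. For the corresponding
$T$, the operator $T^1(v)=(\chi v)\cdot\sigma$ is scalar. So $\chi v=0$, and $H^j(v)$
is diagonal.

Suppose that $H^j(v)$ is not scalar. Then its diagonal entries differ at two strings
$x,x'$ that differ in a single leg $i$. Restrict all legs of $H$ other than $i$ and $j$
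according to $x$. The result $H'$ lies in $\cS_2$, and $(H')^j(v)$ has two different
diagonal entries. This contradicts $v\in\cN(\cS_2)$.
\end{proof}

\section{Classification Theorem for Qubit Interactions}\label{sec:main}

We now combine the preceding sections. The pinning theorem supplies a one-qubit term,
a change of basis turns it into $Z$, and Theorem~\ref{thm:two} takes us to the known
two-qubit classification. Call $\cS$ \emph{locally diagonalizable} if there is a single
$U\in SU(2)$ such that $U^{\otimes k}H(U^\dagger)^{\otimes k}$ is diagonal for each
$H\in\cS$, where $k$ is the arity of $H$.

\begin{theorem}\label{thm:main}
Let $\cS$ be a finite set of qubit interactions, of arbitrary arities, with algebraic
entries. Then $\cS$-\textsc{Hamiltonian} is
\begin{enumerate}
\item in P, if $\cS$ has rank zero;
\item NP-complete, if $\cS$ has rank one and is locally diagonalizable;
\item StoqMA-complete, if $\cS$ has rank one and is not locally diagonalizable;
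\item QMA-complete, if $\cS$ has rank at least two.
\end{enumerate}
\end{theorem}

\begin{proof}
Rank zero is covered by Theorem~\ref{thm:dich}, so we assume that the rank is positive.

We begin with membership. The problem is always in QMA~\cite{KSV}. If the rank is one,
change the basis so that $\cC(\cS)$ is the third coordinate axis. This can be done with
algebraic entries. In case 2 all interactions are now diagonal, and a basis state is an
NP witness. In case 3 every instance is a sum of diagonal terms plus
$\sum_q(\alpha_qX_q+\beta_qY_q)$. Conjugating each qubit $q$ by a suitable diagonal
unitary fixes the diagonal terms, and turns the remaining sum into
$-\sum_q(\alpha_q^2+\beta_q^2)^{1/2}X_q$. All off-diagonal entries are now
non-positive, so the problem is in StoqMA by Theorem~\ref{thm:stoq}.

For hardness, case 2 follows from Theorem~\ref{thm:dich}. In cases 3 and 4, use
Corollary~\ref{cor:pin} to add a one-qubit interaction that is not scalar. Subtract its
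scalar part, rescale it, and change the basis so that it becomes $Z$. Thus
$\cS\cup\{Z\}\le\cS$, where $\cS$ now denotes the language in the new basis. The change
of basis preserves the four cases, and adding $Z$ does not change the coupling space.
Theorem~\ref{thm:two}, applied to $\cS\cup\{Z\}$, gives a language $\cS_2\le\cS$ of
arity at most two, with $\cC(\cS_2)\supseteq\cC(\cS)$.

\medskip\noindent
\emph{Case 4.} The rank of $\cS_2$ is at least two. So $\cS_2$-\textsc{Hamiltonian} is
QMA-complete by Theorem~\ref{thm:cm}.

\medskip\noindent
\emph{Case 3.} Let the unit vector $u$ span $\cC(\cS)$. Each $H\in\cS$ can be written as
\[
H=H'+\sum_j(b_j\cdot\sigma)_j ,
\]
where $H'$ is a linear combination of tensor products of $I$ and $u\cdot\sigma$, and
each $b_j$ is orthogonal to $u$. Since $\cS$ is not locally diagonalizable, $b_j\ne0$
for some $H$ and some $j$. Restrict all other legs of this $H$ to $\ket0\bra0$. The
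result belongs to $\cS_2$, and it has the form
$\alpha I+(b_j+\beta u)\cdot\sigma$. So it is not diagonal in the eigenbasis of
$u\cdot\sigma$. But $u\in\cC(\cS_2)$, so no other basis can diagonalize $\cS_2$. Hence
$\cS_2$ has positive rank and is not locally diagonalizable. By Theorem~\ref{thm:cm},
$\cS_2$-\textsc{Hamiltonian} is StoqMA-complete or QMA-complete. In both cases it is
StoqMA-hard.
\end{proof}

The criterion is effective. The space $\cN(\cS)$ is the solution space of a linear
system, and in rank one it determines the only basis that could diagonalize $\cS$. For
example, $\{X^{\otimes3}\}$ is NP-complete, and
$\{Z^{\otimes3}+X\otimes I\otimes I\}$ is StoqMA-complete. The languages
$\{X\otimes Z\otimes X\}$ and $\{X^{\otimes4},Z^{\otimes4}\}$ are QMA-complete. So is
the scalar spin chirality
$\sum_{\alpha,\beta,\gamma}\epsilon_{\alpha\beta\gamma}\,
\sigma_\alpha\otimes\sigma_\beta\otimes\sigma_\gamma$ on its own.

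For each fixed $\cS$, the hardness reduction is a deterministic polynomial time
algorithm that contains finitely many algebraic constants. The proof of
Theorem~\ref{thm:pin} shows that these constants exist, but gives no bound on the
degree of the polynomial.

\newpage
\noindent{\Large\bf Appendix}

\section{Some Known Results}

We state here the published results on which the proofs depend.

\begin{theorem}[\cite{CM,BH}]\label{thm:cm}
Let $\cS$ be a fixed set of interactions on at most two qubits.
\begin{enumerate}
\item If every member of $\cS$ is 1-local, then $\cS$-\textsc{Hamiltonian} is in P.
\item Otherwise, if $\cS$ is locally diagonalizable, it is NP-complete.
\item Otherwise, suppose that there is $U\in SU(2)$ such that every two-qubit member
$H$ satisfies
$U^{\otimes2}H(U^\dagger)^{\otimes2}=\alpha Z\otimes Z+A\otimes I+I\otimes B$, for some
real $\alpha$ and Hermitian $A,B$ depending on $H$. Then it is StoqMA-complete.
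\item Otherwise it is QMA-complete.
\end{enumerate}
\end{theorem}

In the terminology of Section~\ref{sec:two}, the last case is exactly the case of rank
at least two.

\begin{theorem}[\cite{BBT}]\label{thm:stoq}
For each constant $k$, the ground energy problem with inverse polynomial precision is in
StoqMA for $k$-local qubit Hamiltonians whose terms have real, non-positive
off-diagonal entries. Moreover, StoqMA is contained in QMA.
\end{theorem}

\begin{theorem}[\cite{BCR}]\label{thm:rag}
The following hold.
\begin{enumerate}
\item (Tarski--Seidenberg.) A subset of $\mathbb R^n$ that is described by a first order
formula over the ordered field $\mathbb R$, with real algebraic coefficients, is
semialgebraic over the real algebraic numbers. If it is non-empty, it contains a point
with algebraic coordinates.
\item ({\L}ojasiewicz; Corollary 2.6.7 of \cite{BCR}.) Let $g_1,g_2$ be continuous
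semialgebraic functions on a compact semialgebraic set, such that $g_2$ vanishes
wherever $g_1$ does. Then $|g_1|\ge c\,|g_2|^q$ for some $c>0$ and some integer
$q\ge1$.
\end{enumerate}
\end{theorem}

\section{A Perturbation Estimate}

The following estimate is a form of the second order reductions in~\cite{KKR,OT,BH}. We
need only the least eigenvalue, and for this there is a short direct proof.

\begin{proposition}\label{prop:pert}
Let $H_0\succeq0$ have a non-zero kernel, with projector $P$, and suppose that
$H_0\succeq Q:=I-P$. Let $H_0^{-1}$ be the inverse of $H_0$ on the range of $Q$,
extended by zero. Let $V,W$ be Hermitian, with $PVP=0$ and $\|V\|,\|W\|\le M$, where
$M\ge1$. Let
\[
H_{\rm eff}=PWP-PVH_0^{-1}VP,
\]
regarded as an operator on the range of $P$. Then for $\Delta\ge10M$,
\[
\big|\lambda(\Delta^2H_0+\Delta V+W)-\lambda(H_{\rm eff})\big|=O(M^3/\Delta),
\]
with an absolute implied constant.
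\end{proposition}

\begin{proof}
Put $H=\Delta^2H_0+\Delta V+W$, $G=H_0^{-1}VP$ and $F=I-G/\Delta$. Then $\|G\|\le M$,
$G=QGP$ and $H_0G=QVP$. Since $V=QVP+PVQ+QVQ$, expanding the product gives
$F^\dagger HF=H'+O(M^3/\Delta)$, where
\[
H'=\Delta^2H_0+\Delta QVQ+W+PVH_0^{-1}VP-VG-G^\dagger V .
\]
The blocks of $H'$ satisfy
\[
PH'P=H_{\rm eff},\qquad\|QH'P\|\le2M^2,\qquad QH'Q\succeq\tfrac12\Delta^2Q .
\]
Also $\|H_{\rm eff}\|\le2M^2$. So the $Q$ block lies at least $\Delta^2/4$ above
$\lambda(H_{\rm eff})$. For a unit vector $\psi$, it follows that
\[
\bra\psi H'\ket\psi\ge\lambda(H_{\rm eff})-4M^2\|Q\psi\|+\tfrac14\Delta^2\|Q\psi\|^2
\ge\lambda(H_{\rm eff})-16M^4/\Delta^2 .
\]
Vectors in the range of $P$ show that $\lambda(H')\le\lambda(H_{\rm eff})$. Hence
$\lambda(F^\dagger HF)=\lambda(H_{\rm eff})+O(M^3/\Delta)$, and in particular this
number is $O(M^2)$.

Finally, $F$ is invertible, and it changes squared norms by a factor $1+O(M/\Delta)$.
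Comparing Rayleigh quotients gives
$\lambda(H)=(1+O(M/\Delta))\,\lambda(F^\dagger HF)$, and the estimate follows.
\end{proof}

\end{document}
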